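\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\D}{\mathbb D}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

\title[Critical Ising models without bounded geometry]{Critical Ising models on circle patterns and s-embeddings without bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ising model, circle patterns, s-embeddings, criticality, crossing estimates}
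\subjclass[2020]{82B20, 60K35, 52C26}

\begin{document}

\begin{abstract}
We prove that the Ising model on an s-embedding of the plane is critical whenever the origami map is a strict contraction at large scales. This includes all circle patterns with bounded radii that fill the plane, with no condition on the angles. The transition is continuous, and truncated correlations decay exponentially on both sides of it, at a rate at least linear near the critical point. At criticality we obtain Russo--Seymour--Welsh estimates without the non-degeneracy assumption Exp-Fat.
\end{abstract}

\maketitle

\section{Introduction}

Few planar Ising models have an explicitly known critical point. The classical examples are the square lattice~\cite{Onsager}, biperiodic graphs~\cite{Li,CimDum} and isoradial graphs with Baxter's weights~\cite{Baxter,Lis14}. Lis~\cite{Lis} added circle patterns to this list. Under a bounded angle condition he proved exponential decay of correlations at inverse temperatures $\beta<1$ and, if the radii are bounded, positive magnetization for $\beta>1$. He left open the corresponding question for the more general s-embeddings of Chelkak~\cite{ICM,Che}. There the difficulty is to exclude that the model and its dual are ordered at the same time.

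Later progress came from crossing estimates at $\beta=1$. Chelkak~\cite{Che} proved Russo--Seymour--Welsh (RSW) bounds for s-embeddings with uniformly bounded geometry and a flat origami map. Mahfouf~\cite{Mah} proved them under two much weaker assumptions. The first, $\Lip(\kappa,\delta)$, asks that the origami map be a strict contraction above the scale $\delta$, and it cannot be dropped. The second, Exp-Fat, forbids long chains of exponentially small faces. Together with the argument of Lis, these bounds identify $\beta_c=1$ when all lengths and angles are uniformly bounded above and below~\cite[Sect.~1.3]{Mah}. In this bounded setting Chelkak and Wei~\cite{CW} recently obtained strong RSW estimates. They note that it is not known whether Exp-Fat is needed for the usual ones~\cite[Remark~1.1]{CW}.

In this article we show that $\Lip(\kappa,\delta)$ alone determines the phase diagram. The RSW bounds hold at $\beta=1$, so Exp-Fat is not needed. For $\beta\neq1$ the correlation length is at most a constant times $\delta/|\log\beta|$, which is the correct order near $\beta=1$ on the square lattice. For circle patterns we remove the angle condition and find the optimal growth condition on the radii.

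The proofs rest on three observations. First, an increasing reparametrization of Smirnov's function $H$~\cite{Smirnov} produces an exact solution of the propagation equation for explicitly modified couplings. Second, an s-embedding is an additively weighted Voronoi diagram, so one can insert macroscopic spins into it. The correlation of two such spins is bounded below by a hitting probability of a random walk studied by Chelkak, Laslier and Russkikh~\cite{CLR}. Third, an inequality of Ding, Song and Sun~\cite{DSS} converts the resulting bounds for strips into bounds for annuli.

Several ingredients have close precedents. The use of a null vector to bound the magnetization is due to Lis~\cite{Lis}. Our truncations of $H$ are versions of the boundary modification trick~\cite{CheSmi} and of Chelkak's special cuts~\cite{Che}. Mahfouf modified embeddings outside the region of interest in~\cite{Mah}, and deformed them along with the couplings, by a different method, in~\cite{Mah2}. Hyperbolas were used to describe tangential quads in~\cite{MRT}.

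Sect.~\ref{sec:main} contains the setup and the results. Sect.~\ref{sec:prop} develops the tools, and Sect.~\ref{sec:proofs} gives the proofs. In Sect.~\ref{sec:circle} we treat circle patterns with unbounded radii.

\section{Main results}\label{sec:main}

An \emph{s-embedding} is a locally finite side-to-side tiling of a simply connected domain by non-degenerate, possibly non-convex quadrilaterals, called \emph{quads}. Its vertices are properly coloured white and black, and in each quad the two pairs of opposite sides have the same total length. The white vertices are called \emph{sites}. They form a graph $\mathbb G$ with one edge $e=\{u,u'\}$ for each quad $(u,b_0,u',b_1)$, and the black vertices form its dual $\mathbb G^*$. The \emph{origami map} $Q$ is the function on the vertices, unique up to an additive constant, such that
\[
Q(b)-Q(u)=|b-u|\qquad\text{for every side }(u,b)\text{ with $u$ white.}
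\]

By the condition on the sides, $b_0$ and $b_1$ lie on one branch of a hyperbola with foci $u,u'$. We write this branch as
\begin{equation}\label{eq:arc}
z(t)=u+\xi(t)^2=u'+\dot\xi(t)^2,\qquad \xi(t)=\omega\,(p\cosh t+iq\sinh t),
\end{equation}
with $p,q>0$ and $|\omega|=1$. We choose the labels so that $b_j=z(t_j)$ with $t_0<t_1$, and set
\[
J_e=\tfrac12(t_1-t_0).
\]
These are the coupling constants of~\cite{Che}, since they are determined by the propagation equation~\eqref{eq:prop} below.

A \emph{circle pattern} is a planar graph $\mathbb G^*$ in which every face is inscribed in a circle whose center lies in the closed face. We assume that the faces tile a simply connected domain in a locally finite way, and that the centers are distinct. Taking the centers as sites gives an s-embedding by kites. Here $Q=0$ on the black vertices, and $-Q(u)$ is the radius of the circle at $u$. If $\theta,\theta'$ are the half-angles of a kite at $u,u'$, then~\eqref{eq:arc} gives
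\[
\tanh^2J_e=\tan\tfrac\theta2\tan\tfrac{\theta'}2,
\]
which is the definition in~\cite{Lis}.

We write $\langle\cdot\rangle^+_\beta$ for the infinite volume Ising state on $\mathbb G$ with couplings $\beta J$ and `$+$' boundary conditions. We also use the FK--Ising measures with parameters $1-e^{-2\beta J_e}$, together with their standard properties~\cite{Grimmett}. The dual couplings are defined by $\sinh 2J\sinh 2J^*=1$.

Let $\kappa<1$ and $\delta>0$. Following~\cite{CLR,Che}, we say that $\Lip(\kappa,\delta)$ holds in a set if
\[
|Q(v)-Q(v')|\le\kappa|v-v'|\qquad\text{whenever }|v-v'|\ge\delta,
\]
for all vertices $v,v'$ of quads meeting this set. All sides of these quads are then shorter than $\delta$. A circle pattern with radii at most $R$ satisfies $\Lip(\frac12,2R)$. Throughout, $c$ and $C$ are positive constants that depend only on $\kappa$, the symbol $\D(z,r)$ denotes a disc, and
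\[
m=|\log\beta|/\delta .
\]

\begin{theorem}\label{thm:main}
Consider an s-embedding that tiles the plane and satisfies $\Lip(\kappa,\delta)$. Then $\beta_c=1$. More precisely, let $u,v$ be sites with $|u-v|\ge C\delta$.
\begin{itemize}
\item[(i)] If $\beta\le1$, then $\langle\sigma_v\rangle^+_\beta=0$ and
\[
\langle\sigma_u\sigma_v\rangle^+_\beta\le C\Big(\frac{\delta}{|u-v|}\Big)^{c}e^{-cm|u-v|}.
\]
\item[(ii)] If $\beta>1$, then $\langle\sigma_v\rangle^+_\beta>0$ and
\[
\langle\sigma_u\sigma_v\rangle^+_\beta-\langle\sigma_u\rangle^+_\beta\langle\sigma_v\rangle^+_\beta\le Ce^{-cm|u-v|}.
\]
\end{itemize}
\end{theorem}

This is a consequence of the next two results. The first is local. At $\beta=1$ it applies both to the model and to its dual, and so gives the RSW estimate for annuli.

\begin{theorem}\label{thm:cross}
Suppose that an s-embedding covers $\D(z,3L)$ and satisfies $\Lip(\kappa,\delta)$ there, with $L\ge C\delta$. Let $\phi$ be the FK--Ising measure on the edges with an endpoint in $\D(z,2L)\setminus\D(z,L)$, with arbitrary boundary conditions. If $\beta\le1$, then
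\[
\phi\big(\text{no open path joins $\D(z,L)$ to the complement of $\D(z,2L)$}\big)\ge\exp\big(-Ce^{-cmL}\big).
\]
If $\beta\ge1$, then the same holds for the dual model.
\end{theorem}

\begin{theorem}\label{thm:mag}
Consider any s-embedding whose sides have length at most $\delta$, and let $r_v$ be the length of the longest side at a site $v$. Then for all $\beta>1$,
\[
\langle\sigma_v\rangle^+_\beta\ge\big(1-\beta^{-r_v/\delta}\big)^{1/2}.
\]
\end{theorem}

For circle patterns, $r_v$ is the radius at $v$. The bound of~\cite[Theorem~2.1(ii)]{Lis} is of order $\beta-1$ near $\beta=1$ and requires bounded angles. Theorem~\ref{thm:mag} removes this requirement and gives the order $\sqrt{\beta-1}$. On the other hand, the exponential decay in~\cite[Theorem~2.1(i)]{Lis} is measured in the graph distance and needs no condition on the radii, so it is not contained in Theorem~\ref{thm:main}. The two distances are comparable under bounded geometry.

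The radii may also grow.

\begin{corollary}\label{cor:circle}
Consider a circle pattern that tiles the plane. If
\[
r_v=o\big(|v|/\log\log|v|\big)\qquad\text{as }|v|\to\infty,
\]
then $\langle\sigma_v\rangle^+_\beta>0$ if and only if $\beta>1$. The statement is false with $O$ in place of $o$.
\end{corollary}

\section{The propagation equation and the fermionic observable}\label{sec:prop}

In this section we recall the propagation equation, construct new solutions of it (Lemma~\ref{lem:phi}), and describe the associated random walk.

\subsection*{Cells}
The \emph{arc} of an edge $\{u,u'\}$ is the curve $z([t_0,t_1])$. The segments joining it to $u$ and to $u'$ sweep two sectors, which lie on opposite sides of the hyperbola and together form the quad. The \emph{cell} of $u$ is the union of its sectors, and it is star-shaped about $u$. We extend $Q$ by
\[
Q(z)=Q(u)+|z-u|\qquad\text{on the cell of }u.
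\]
The extension is continuous, and hence $1$-Lipschitz on every disc covered by the tiling. The cells thus form an additively weighted Voronoi diagram. Since $|\xi|^2$ is convex, the cell of $u$ lies within distance $r_u$ of $u$. Where $\Lip(\kappa,\delta)$ holds, we therefore have
\begin{equation}\label{eq:lip}
|Q(z)-Q(z')|\le\kappa|z-z'|+5\delta .
\end{equation}

Set
\[
H(z)=\tfrac12\big(Q(z)+\Re z\big).
\]
On the cell of $u$ we have $H(z)=H(u)+(\Re\sqrt{z-u})^2$. In particular, $H$ is nondecreasing along the segments issued from $u$ in its cell. It is also nondecreasing along horizontal lines from left to right, and strictly so except on the leftward rays from the sites. We call $H(z)$ the \emph{level} and $y=\Im z$ the \emph{height} of $z$.

\subsection*{Solutions}
For the following standard facts see~\cite{KC}, \cite[Sect.~3]{CCK} and \cite[Sect.~2]{Che}. They apply to any planar quadrangulation with real couplings.

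A \emph{spinor} is a two-valued function on the sides that changes sign when continued around any quad or any vertex. In a quad, choose its branch continuously along $(u,b_0),(u,b_1),(u',b_1),(u',b_0)$. The spinor $X$ is a \emph{solution} if in every quad
\begin{equation}\label{eq:prop}
\begin{pmatrix}X(u,b_1)\\X(u',b_1)\end{pmatrix}
=\begin{pmatrix}\cosh 2J_e&\sinh 2J_e\\ \sinh 2J_e&\cosh 2J_e\end{pmatrix}
\begin{pmatrix}X(u,b_0)\\X(u',b_0)\end{pmatrix}.
\end{equation}
For positive couplings, this equation is invariant under exchanging the colours and replacing $J$ by $J^*$. If $X$ and $Y$ are solutions, then the increments
\begin{equation}\label{eq:I}
I(b)-I(u)=X(u,b)Y(u,b)
\end{equation}
are consistent around each quad, and define a function $I=I[X,Y]$ up to a constant.

Consider a finite planar graph and a side $(u_0,b_0)$ of its quadrangulation of the sphere. The \emph{fermionic observable} with source $(u_0,b_0)$ is a spinor $Y$ with
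\begin{equation}\label{eq:obs}
|Y(u,b)|=\Big|\Big\langle\sigma_{u_0}\sigma_u\prod_{\{v,v'\}}e^{-2J_{\{v,v'\}}\sigma_v\sigma_{v'}}\Big\rangle\Big|,
\end{equation}
where the product is over the edges crossed by a dual path from $b_0$ to $b$. It satisfies~\eqref{eq:prop} in every quad, provided that the opposite values $\pm1$ are used at the source in the two adjacent quads. If $J\ge0$, then $|Y|\le1$.

On an s-embedding, $\sqrt{b-u}$ is a complex solution by~\eqref{eq:arc}. From now on,
\[
X(u,b)=\Re\sqrt{b-u}.
\]
Then $I[X,X]=H$ and $I[X,\Im\sqrt{b-u}]=y/2$. Exchanging the colours and rotating by $\pi$ gives the \emph{dual embedding}. It has couplings $J^*$ and the same $X$, and $H$ is replaced on the vertices by a constant minus $H$. The condition $\Lip(\kappa,\delta)$ is preserved.

We always rotate the embedding so that no side is horizontal. Around a vertex the argument of $\sqrt{b-u}$ increases by $\pi$. Hence there is exactly one quad in which $X$ changes sign at this vertex, and we call it the \emph{quad of} the vertex. The quad of a site $u$ is the one entered by the leftward ray from $u$. Its other site, the \emph{parent} of $u$, has a lower level than $u$. By~\eqref{eq:prop}, $H$ increases along the arc of the quad of a black vertex $b$ as one moves away from $b$.

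\subsection*{Reparametrization}
For a nondecreasing function $\Phi$, put $\Phi[s,t]=(\Phi(t)-\Phi(s))/(t-s)$. Define
\[
X^\Phi(u,b)=X(u,b)\sqrt{\Phi[H(u),H(b)]}
\]
and
\begin{equation}\label{eq:Jphi}
J^\Phi_{\{u,u'\}}=\frac12\int_{t_0}^{t_1}\frac{\Phi'(H)\,dt}{\sqrt{\Phi[H(u),H]\,\Phi[H(u'),H]}},\qquad H=H(z(t)).
\end{equation}
The integrand is taken to be zero where $\Phi'(H)=0$.

\begin{lemma}\label{lem:phi}
Let $T\le\infty$. Let $\Phi$ be continuous, $C^1$ with positive derivative up to $T$, and constant after $T$. Then $X^\Phi$ is a solution for the couplings $J^\Phi$, and $I[X^\Phi,X^\Phi]=\Phi(H)$.

Suppose also that the sides have length at most $\delta$, and that $\log\Phi'$ is $\lambda$-Lipschitz below $T$. Then $J^\Phi\le e^{\lambda\delta}J$, and if $T=\infty$, then $J^\Phi\ge e^{-\lambda\delta}J$.
\end{lemma}

\begin{proof}
Let $x=\Re\xi$. Along the arc we have $\ddot x=x$ and $H=H(u)+x^2=H(u')+\dot x^2$. Suppose that $H(u),H(u')<T$, and set
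\[
f=x\sqrt{\Phi[H(u),H]},\qquad g=\dot x\sqrt{\Phi[H(u'),H]}.
\]
Differentiating $f^2=\Phi(H)-\Phi(H(u))$ and $g^2=\Phi(H)-\Phi(H(u'))$ gives $\dot f=\varrho g$ and $\dot g=\varrho f$, where $\varrho$ is the integrand in~\eqref{eq:Jphi}. Integrating this system gives~\eqref{eq:prop} with the coupling $J^\Phi$. If $H(u)\ge T$ or $H(u')\ge T$, then $f$ and $g$ are constant and $J^\Phi=0$, so~\eqref{eq:prop} holds again.

The bounds follow because $H-H(u)$ and $H-H(u')$ lie in $[0,\delta]$ along the arc.
\end{proof}

Formula~\eqref{eq:Jphi} also shows that $J^\Phi_e\le J_e$ if $\Phi$ is concave from the lower of the levels of $u,u'$ onwards.

\subsection*{The random walk}
Suppose that $\Phi'>0$ everywhere. Let $Y$ be a solution for the couplings $J^\Phi$, and let $I=I[X^\Phi,Y]$. In the quad of a site $u$, the values $x_j=X^\Phi(u,b_j)$ have opposite signs. With $s=2J^\Phi_e$, equations~\eqref{eq:prop} and~\eqref{eq:I} give
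\[
\sinh^2\!s\,\big(I(u')-I(u)\big)+\sum_{j=0,1}\Big(1-\frac{x_{1-j}}{x_j}\cosh s\Big)\big(I(b_j)-I(u)\big)=0.
\]
The three coefficients are positive and do not depend on $Y$. By duality, a similar identity holds at black vertices. Normalizing the coefficients defines a random walk that jumps from each vertex to one of the other three vertices of its quad. All functions $I[X^\Phi,Y]$, and in particular $\Phi(H)$, are martingales for this walk.

For $\Phi(t)=t$, the point $Z=H+iy/2$ is a martingale, and we obtain the walk on the S-graph of~\cite[Sect.~2]{Che}. It is the trace on the black and white vertices of the forward walk on a T-graph of~\cite{CLR}, built by cutting each quad into four triangles at its incenter. The origami map of these triangles is $1$-Lipschitz and agrees with $Q$ at our vertices, so it also satisfies $\Lip$, with other constants. We use the uniform crossing property of this walk in the following form, obtained by concatenating boundedly many rectangles. It does not require Exp-Fat.

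\begin{theorem}[{\cite[Sect.~6.3]{CLR}}]\label{thm:CLR}
Let $\rho\ge C\delta$, and let $\Gamma$ be a horizontal or vertical segment of length at most $K\rho$ in the $Z$-plane. Suppose that $\Lip(\kappa,\delta)$ holds in the part of the embedding corresponding to the $C\rho$-neighbourhood of $\Gamma$. Start the walk within distance $\rho/4$ of one end of $\Gamma$. Then, with probability at least $c(\kappa,K)>0$, it comes within distance $\rho/4$ of the other end before leaving the $\rho$-neighbourhood of $\Gamma$.
\end{theorem}

\section{Proofs of main results}\label{sec:proofs}

For disjoint sets of sites $U,W$, we write $\langle\sigma_U\sigma_W\rangle$ for the correlation of the two spins obtained by merging $U$ and merging $W$. It is zero if either set is empty. We first show that $\artanh\langle\sigma_U\sigma_W\rangle$ is subadditive. We then bound it across a strip of levels (Proposition~\ref{prop:strip}), and deduce the theorems.

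\begin{lemma}\label{lem:sub}
In a finite ferromagnetic Ising model, for a vertex $o$ and sets $W_j$ not containing it,
\[
\artanh\langle\sigma_o\sigma_{W_1\cup\dots\cup W_N}\rangle\le\sum_{j=1}^N\artanh\langle\sigma_o\sigma_{W_j}\rangle .
\]
\end{lemma}

\begin{proof}
Ding, Song and Sun~\cite[Theorem~1.1]{DSS} proved that for external fields $g$ and $h$ with $h\ge0$,
\[
\langle\sigma_o\rangle_{g+h}-\langle\sigma_o\rangle_{g-h}\le2\langle\sigma_o\rangle_h .
\]
Let $F(g)=\artanh\langle\sigma_o\rangle_g$. Adding $t$ to $g_o$ adds $t$ to $F(g\pm h)$. Choosing $t=-\frac12(F(g+h)+F(g-h))$ gives
\[
F(g+h)-F(g-h)\le2F(h).
\]
If also $g\ge0$, we add the same inequality with $g$ and $h$ exchanged. Since $F$ is odd, we get $F(g+h)\le F(g)+F(h)$. It remains to iterate, and to let the fields on the sets $W_j$ tend to infinity.
\end{proof}

Fix $K\ge1$. Until the end of the proof of Proposition~\ref{prop:strip}, the constants may also depend on $K$. Let $w\ge C\delta$, and suppose that the embedding covers $\D(0,Cw)$ and satisfies $\Lip(\kappa,\delta)$ there. The additive constant in $Q$ is any generic number. Let $G$ be the graph induced by the sites in $\D(0,Kw)$, and let $U$ and $W$ be its sets of sites with $H<-w$ and $H>3w$ respectively. For $\lambda\ge0$, let $\Phi_\lambda$ be the concave $C^1$ function with
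\[
\Phi_\lambda'(t)=e^{-\lambda t}\ \text{ on }[-w,0],\qquad \Phi_\lambda'\ \text{ constant on }(-\infty,-w]\text{ and on }[0,\infty).
\]

\begin{proposition}\label{prop:strip}
On the graph $G$ with free boundary conditions,
\begin{itemize}
\item[(a)] $\langle\sigma_U\sigma_W\rangle\le1-c$ for the couplings $J$;
\item[(b)] $\langle\sigma_U\sigma_W\rangle\le Ce^{-\lambda w/4}$ for the couplings $J^{\Phi_\lambda}$.
\end{itemize}
\end{proposition}

We may assume that $U$ and $W$ are nonempty, so that $|H(0)|\le Cw$. The proof uses an auxiliary embedding, which we now construct.

\subsection*{Inserting four sites}
Let $r=40w/(1-\kappa)$ and $r'=3r/(1-\kappa)$. Given a height $|y|\le Cw$ and a level $\ell=\pm2w$, by~\eqref{eq:lip} there is a point $z_0$ of this height and level with $|z_0|\le Cw$. Put
\[
a=z_0+r,\qquad f_a(z)=Q(z_0)-r+|z-a|.
\]
The set $\{f_a\le Q\}$ is star-shaped about $a$, because $Q$ is $1$-Lipschitz. By~\eqref{eq:lip}, it contains $\D(a,15w)$ and is contained in $\D(z_0,r')$. We replace $Q$ by $\min(Q,f_a)$, and declare $a$ a new site with this set as its cell. The level of $a$ is $\ell$.

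Each old cell is unchanged, shrinks to a star-shaped set, or disappears. In general position all cells are bounded by arcs of hyperbolas. Joining each site to the endpoints of its arcs therefore gives a new s-embedding.

With $d=r'+w$, we insert four sites $A_0,A,B,B_0$, of levels $-2w,2w,2w,-2w$, at the heights
\[
y_B=-y_A=Kw+2d,\qquad y_{B_0}=-y_{A_0}=Kw+6d.
\]
We perturb these heights and $r$ slightly to ensure general position. The four cells lie in disjoint horizontal strips, and the embedding is unchanged in $\D(0,(K+1)w)$. From now on $Q$, $H$, $X$ and $J$ refer to the new embedding.

Next we choose a domain. A generic level set of $H$ is the graph of a continuous function of $y$. The curve $\{H=7w/2\}$ lies in the cell of each inserted site $a$ whenever $|y-y_a|\le w$. The same is true of $\{H=-3w/2\}$ for $a=A_0,B_0$.

Take the piece of the first curve from its last exit from the cell of $A_0$ to its first entrance into the cell of $A$. It visits only cells of old sites. Replace each point where it meets an arc by an endpoint of that arc. Join consecutive points through the site of the cell between them, attach $A_0$ and $A$ at the two ends, and erase loops. This gives a simple path $P_1$ of sides from $A_0$ to $A$, whose inner vertices are within $2\delta$ of the piece. Construct $P_2$ from $A$ to $B$ and $P_3$ from $B$ to $B_0$ in the same way, and $P_0$ from $B_0$ to $A_0$ along $\{H=-3w/2\}$.

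The inner vertices of $P_1,P_2,P_3$ have $H>3w$, and their heights lie strictly between those of the ends of their path. All vertices of $P_0$ have $H<-w$. The four paths form a simple closed curve, which bounds a union of quads $\Omega$. Two properties follow from the construction.
\begin{itemize}
\item[($\Omega$1)] The open rightward half-line from $A$ is outside $\Omega$, and the leftward direction at $A$ points into $\Omega$. In particular, $H\le2w$ on $\Omega\cap\{y=y_A\}$. The same holds for $B$.
\item[($\Omega$2)] At heights between the cells of $A_0$ and $B_0$, the set $\Omega$ contains all points with $-w\le H<2w$. Away from the heights of the cells of $A$ and $B$, it also contains those with $2w\le H\le3w$.
\end{itemize}

Let $h\in\{-w,0\}$. Let $\Phi$ be continuous, $C^1$ with positive derivative on $[h,3w]$, and constant on each side of this interval. Define $G_h$ from the graph of the quads of $\Omega$ by deleting the sites with $H>3w$, merging those with $H<h$ into one vertex $\g$, and removing loops. We give $G_h$ the couplings $J^\Phi$, which are finite on its edges.

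\begin{lemma}\label{lem:key}
In $G_h$ we have
\begin{equation}\label{eq:exact}
\langle\sigma_A\sigma_\g\rangle^2=\langle\sigma_B\sigma_\g\rangle^2=\frac{\Phi(3w)-\Phi(2w)}{\Phi(3w)-\Phi(h)}.
\end{equation}
If $h=0$ and $\Phi(t)=t$ on $[0,3w]$, then moreover $\langle\sigma_A\sigma_B\rangle\ge\frac13+c$.
\end{lemma}

\begin{proof}
\emph{Approximation.} Let $\Phi_\eps$ agree with $\Phi$ on $[h,3w]$. Outside this interval, set $\Phi_\eps'(t)=\Phi'(t^*)e^{-|t-t^*|/\eps}$, where $t^*$ is the nearest endpoint and the derivative is one-sided. Consider the Ising model on the quads of $\Omega$ with couplings $J^{\Phi_\eps}$, in which the sites of $P_0$ are merged into $\g$. It is planar, and the black vertices of $P_1,P_2,P_3$ all belong to its outer face $b_\infty$.

Let $\eps\to0$ in~\eqref{eq:Jphi}. The couplings of the edges of $G_h$ converge to $J^\Phi$. Those joining a site above level $3w$ to a site below it tend to zero. Now let $u$ be a site with $H(u)<h$ and parent $u'$. Their arc contains an interval on which $H<h$, and there the integrand is at least $\eps^{-1}\sqrt{(H-H(u))(H-H(u'))}$. Their coupling thus tends to infinity. Following parents, every site of $\Omega$ with $H<h$ is joined to $P_0$ by such edges. Hence the correlations of $A,B,\g$ converge to those of $G_h$. Below, $o(1)$ refers to $\eps\to0$ with the graph fixed.

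\emph{Boundary values.} Let $Y$ be the observable with source $(A,b_\infty)$. It is a solution in every quad of $\Omega$, so $I=I[X^{\Phi_\eps},Y]$ is defined on the vertices of $\Omega$. On the boundary sides with both ends above $3w$, or both ends below $h$, we have $X^{\Phi_\eps}=o(1)$ and $|Y|\le1$. Therefore, up to $o(1)$, the function $I$ is a constant $I_j$ on the inner vertices of $P_j$ for $j=1,2,3$, and a constant $I_0$ on all of $P_0$.

Write $\eta=\Phi(3w)-\Phi(2w)$ and $D=\Phi(3w)-\Phi(h)$. Go around $B$ inside $\Omega$, from one boundary side to the other. This is a full turn in the planar graph of the Ising model, so $Y$ arrives with the opposite value. At $A$ it arrives with the same value, because of the source. By ($\Omega$1), $X$ changes sign in both cases. Using~\eqref{eq:I} and~\eqref{eq:obs}, we get, up to $o(1)$,
\begin{gather*}
I_2-I(B)=I_3-I(B)=\pm\sqrt\eta\,\langle\sigma_A\sigma_B\rangle,\qquad I_1-I(A)=I(A)-I_2=\pm\sqrt\eta,\\
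|I_1-I_0|=|I_3-I_0|=\sqrt D\,\langle\sigma_A\sigma_\g\rangle .
\end{gather*}
Choose the sign of $Y$ and the additive constant in $I$ so that $I_2=I_3=0$, $I(A)=\sqrt\eta$ and $I_1=2\sqrt\eta$. The last relation forces $I_0=\sqrt\eta$, and so $\langle\sigma_A\sigma_\g\rangle=\sqrt{\eta/D}$. Exchanging $A$ and $B$ completes the proof of~\eqref{eq:exact}.

\emph{A hitting probability.} Now let $h=0$ and $\Phi(t)=t$ on $[0,3w]$, so that $\eta=w$ and $D=3w$. Start the walk associated with $X^{\Phi_\eps}$ from $B$, and absorb it at all other vertices of $\partial\Omega$. This is well defined, since the quad of $B$ lies in $\Omega$. The walk is absorbed almost surely, because it can reach $\partial\Omega$ from every vertex by following parents or increasing arcs. The function
\[
I-\sqrt w\,\frac{3w-\Phi_\eps(H)}{3w}
\]
is a martingale. It equals $2\sqrt w+o(1)$ on the inner vertices of $P_1$, and it is at least $-o(1)$ at the other absorbing vertices. Optional stopping gives
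\[
\langle\sigma_A\sigma_B\rangle\ge\tfrac13+2\,\mathbb P(\text{the walk is absorbed at an inner vertex of }P_1)-o(1).
\]
It remains to bound this probability below, uniformly for small $\eps$. We do so in three steps.

First, run the walk until $H\le w$, or $H\ge5w/2$, or $|y-y_B|\ge d$. Until then, every step either lands at $B$ or changes $H$ and $y$ by at most $2\delta$. This includes the steps from $B$, whose quad contains the end of its leftward ray, where $H=2w$ and $y=y_B$. In particular, the walk is not absorbed before this time. Optional stopping for $H$ shows that it stops with $H\ge5w/2$ with probability at most $(w+2\delta)/(\frac32w+2\delta)\le\frac34$.

Second, suppose that it stops in one of the other two ways. In the $Z$-plane, consider the route that goes from its position horizontally to level $w$, then vertically to height $y_A-2d$, and then horizontally to level $2.9w$. The cells of $A$ and $B$ have levels at least $2w$, both before and after the insertion. Hence the $w/100$-neighbourhood of the route stays away from all inserted cells. It also lies in $\{0<H<3w\}$, and in $\Omega$ by ($\Omega$2). There our walk coincides with the walk of the original embedding. By Theorem~\ref{thm:CLR}, with probability at least $c$ it reaches a vertex with $H\ge2.8w$ and $y<y_A$.

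Third, $\Phi_\eps(H)$ is a martingale bounded above by $3w+\eps$. So with probability at least $\frac12$ the walk is then absorbed without visiting $\{H\le2.1w\}$. In this case it avoids the inserted sites, and its consecutive positions are joined by at most two sides of $\Omega$, each of length at most $\delta$. It thus traces a curve in $\Omega\cap\{H>2w\}$. By ($\Omega$1), this curve cannot cross the line $y=y_A$. The walk is therefore absorbed at an inner vertex of $P_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strip}]
Let $N$ be the graph $G_0$ with $\g$ removed, with the couplings from the second part of Lemma~\ref{lem:key}. Deleting $\g$ removes a nonnegative field. By the GHS inequality~\cite{GHS}, this can only increase the truncated two-point function. Hence
\begin{equation}\label{eq:mu}
\mu:=\langle\sigma_A\sigma_B\rangle_N\ge\tfrac13+c-\tfrac13=c.
\end{equation}
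By concavity, the couplings of $N$ are at most $J$.

Delete the edges of $N$ with zero coupling. Draw each remaining edge as two segments, joining its sites to a point of its arc with $H<3w$. The drawing lies in $\Omega\cap\{0<H<3w\}$. Regard the rightward half-lines from $A$ and $B$ as one extra edge through infinity. Let $F_+$ be the face adjacent to this edge that lies between the half-lines, and let $F_-$ be the other adjacent face. Since $H$ is monotone on horizontal lines,
\begin{equation}\label{eq:faces}
\text{a point of $\D(0,(K+1)w)$ lies in $F_+$ if $H>3w$, and in $F_-$ if $H<0$.}
\end{equation}

(a) Pass to the dual embedding, with $2w-H$ in place of $H$. It then suffices to prove the claim for the graph $G^*$ induced by the black vertices in $\D(0,Kw)$, with couplings $J^*$, and with $U,W$ defined by the same inequalities.

By Kramers--Wannier duality, the spins of $F_+$ and $F_-$ in the dual of $N$ have correlation $(1-\mu)/(1+\mu)$. Here the extra edge separates the two faces but carries no dual coupling. An edge of $G^*$ either has both ends in one face, or crosses an edge of $N$ whose dual coupling is at least its own. By~\eqref{eq:faces}, $U\subset F_-$ and $W\subset F_+$. The Griffiths inequality and~\eqref{eq:mu} give
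\[
\langle\sigma_U\sigma_W\rangle_{G^*}\le\frac{1-\mu}{1+\mu}\le1-c.
\]

(b) Let $\Phi$ equal $\Phi_\lambda$ on $[-w,3w]$ and be constant on each side. Let $\phi$ be the FK--Ising measure of $G_{-w}$. This graph contains $N$ with the same couplings. So with probability at least $\mu$ there is an open path from $A$ to $B$ in $N$.

Such a simple path, together with the half-lines, splits the plane into a right part containing $F_+$ and a left part containing $F_-$. Let $\gamma$ be the open simple path with the smallest right part. It is determined by the edges on it and to its right. Given $\gamma$, the edges to its left dominate the FK--Ising model on these edges with $\gamma$ merged into a single vertex.

We compare this model with $G$. By~\eqref{eq:faces}, $U$ is to the left of $\gamma$ and $W$ is to its right. Merge into $W$ all sites of $G$ lying on $\gamma$ or to its right, which can only increase $\langle\sigma_U\sigma_W\rangle$. Every edge that is not now a loop has a site to the left of $\gamma$, and it belongs to $G_{-w}$ by ($\Omega$2). Its arc does not meet $\gamma$, so it lies to the left, and $H\le3w$ on it by~\eqref{eq:faces}. The truncation of $\Phi_\lambda$ at $3w$ therefore does not affect its coupling. The truncation at $-w$ can only increase it, by~\eqref{eq:Jphi}. Consequently
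\[
\phi(B\leftrightarrow\g\mid\gamma)\ge\langle\sigma_U\sigma_W\rangle_{G},
\]
with the couplings $J^{\Phi_\lambda}$ on $G$. Averaging over $\gamma$, and using~\eqref{eq:exact} and Jensen's inequality, we obtain
\[
\mu\,\langle\sigma_U\sigma_W\rangle_G\le\langle\sigma_B\sigma_\g\rangle
=\Big(\frac{w}{3w+\int_0^we^{\lambda t}dt}\Big)^{1/2}\le e^{-\lambda w/4}.\qedhere
\]
\end{proof}

We now return to the original embedding and prove the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
If $\beta\le1$, then $\beta J\le J^{\Phi_m}\le J$ by Lemma~\ref{lem:phi} and concavity.

Let $\beta\ge1$, and let $H^*=k-H$ be the level function of the dual embedding. Applying $\Phi_m$ to $H^*$ produces the same spinor as applying $\Psi(t)=-\Phi_m(k-t)$ to $H$. A nonvanishing solution determines the couplings, so $(J^*)^{\Phi_m}=(J^\Psi)^*$. Since $J^\Psi\le\beta J$ by Lemma~\ref{lem:phi}, we get $(\beta J)^*\le(J^*)^{\Phi_m}\le J^*$.

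Thus both parts of Proposition~\ref{prop:strip} apply to the model in the theorem, where we use the dual embedding if $\beta\ge1$. They give
\begin{equation}\label{eq:strip}
\artanh\langle\sigma_U\sigma_W\rangle\le Ce^{-mw/4},
\end{equation}
for every generic rotation and additive constant.

Take a point $z'$ with $|z'-z|=3L/2$ as the origin, and normalize $Q(0)=0$. Let $w$ be a small constant multiple of $L$. Choose at most $C$ generic unit vectors $n_j$ such that $\max_j\Re(\bar n_j\zeta)\ge\frac{1+\kappa}2|\zeta|$ for all $\zeta$. Put $H_j(\zeta)=\frac12(Q(\zeta)+\Re(\bar n_j\zeta))$, $M=40/(1-\kappa)$ and $K=M+1$.

Let $S$ be the set of sites in $\D(0,w)$, and let $S'$ be the set of sites in $\D(0,Kw)\setminus\D(0,Mw)$. On $S$ we have $H_j\le w$ for all $j$. By~\eqref{eq:lip}, every site of $S'$ has $H_j>9w$ for some $j$. We apply~\eqref{eq:strip} to each $H_j$, shifted by a generic constant close to $3w$. Lemma~\ref{lem:sub} and the Griffiths inequality give
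\[
\tau:=\artanh\langle\sigma_S\sigma_{S'}\rangle_G\le Ce^{-mw/4}.
\]
If $S$ and $S'$ are wired together, then the probability that no open path joins them is $e^{-2\tau}$. Under any other boundary conditions it is at least as large.

Finally, cover the circle $|z'-z|=3L/2$ by at most $C$ discs of radius $w/2$ centered on it. An open path crossing the annulus in the theorem joins $S$ to $S'$ for one of their centers. The FKG inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mag}]
Let $(v,b)$ be a longest side at $v$. Rotate the embedding so that $X(v,b)^2$ is arbitrarily close to $r_v$. Put $T=H(b)$ and $\Phi(t)=e^{m\min(t,T)}$. By Lemma~\ref{lem:phi}, $J^\Phi\le\beta J$.

Let $\Omega$ be a finite union of quads, bounded by a simple path, with $v$ and $b$ in its interior. Starting from $b$, follow the arcs of the quads of successive black vertices until reaching some $b_0\in\partial\Omega$. On these arcs $H\ge T$, so their couplings $J^\Phi$ vanish.

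Add a vertex $\g$ outside $\Omega$, joined to all sites of $\partial\Omega$. This creates a quad $(u,b',\g,b'')$ for each such site $u$. We extend $X^\Phi$ by $X^\Phi(\g,b')^2=\Phi(H(b'))$. In the new quad at $u$, we have
\[
X^\Phi(u,\cdot)^2-X^\Phi(\g,\cdot)^2=-\Phi(H(u))<0
\]
at both $b'$ and $b''$. So if the two values $X^\Phi(\g,\cdot)$ have the same sign, then~\eqref{eq:prop} holds for some real, possibly negative, coupling between $u$ and $\g$. Choose the signs successively around $\partial\Omega$, starting from $b_0$. We obtain a solution on the sphere, except that it may take two opposite values $\pm e^{mT/2}$ at $(\g,b_0)$.

Let $Y$ be the observable of this model with source $(v,b)$. Sum the increments~\eqref{eq:I} around all quads. All terms cancel except those at $(v,b)$ and $(\g,b_0)$, and hence
\[
|X^\Phi(v,b)|\le e^{mT/2}\,|Y(\g,b_0)|=e^{mT/2}\,|\langle\sigma_v\sigma_\g\rangle|.
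\]
The equality holds by~\eqref{eq:obs}, because the dual path from $b$ to $b_0$ crosses only zero couplings.

Ginibre's inequality~\cite{Ginibre} states that $|\langle\sigma_v\sigma_\g\rangle_{J'}|\le\langle\sigma_v\sigma_\g\rangle_{J''}$ whenever $|J'|\le J''$. So $|\langle\sigma_v\sigma_\g\rangle|$ is at most the magnetization at $v$ in $\Omega$, with couplings $\beta J$ and `$+$' spins on $\partial\Omega$. Since $X^\Phi(v,b)^2=e^{mT}(1-e^{-mX(v,b)^2})$, the theorem follows by letting $\Omega$ exhaust the tiling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi$ be the wired infinite volume FK--Ising measure.

(i) Both $\langle\sigma_v\rangle^+_\beta$ and $\langle\sigma_u\sigma_v\rangle^+_\beta$ are at most the probability that $v$ is connected to distance $|u-v|$. Apply Theorem~\ref{thm:cross} to the annuli around $v$ with $L=4^{-k}|u-v|\ge C\delta$, $k\ge1$. The largest one is crossed with probability at most $Ce^{-cm|u-v|}$. Conditionally on the others, each one is crossed with probability at most $1-c$. This gives the bound, and letting $u\to\infty$ gives $\langle\sigma_v\rangle^+_\beta=0$.

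(ii) The magnetization is positive by Theorem~\ref{thm:mag}. Put $L=|u-v|/10$. We may assume that $mL\ge1$. Let $E_u$ be the event that $u$ is connected to the complement of $\D(u,L)$, and define $E_v$ likewise.

A dual circuit around $u$ whose maximal distance from $u$ lies in $[\rho,2\rho)$ has diameter at least $\rho$. It therefore crosses one of boundedly many annuli of inner radius $\rho/8$. Summing the bound of Theorem~\ref{thm:cross} over dyadic $\rho\ge L/2$ gives
\[
\phi(E_u)-\phi(u\leftrightarrow\infty)\le Ce^{-cmL},
\]
and the same holds for $v$.

Let $\phi'$ be the wired measure in $\D(u,5L)$. Then $\phi(E_u\mid E_v)\le\phi'(E_u)$. On the other hand, by Theorem~\ref{thm:cross}, with probability at least $1-Ce^{-cmL}$ there is an open circuit in $\D(u,5L)$ surrounding $\D(u,3L/2)$. Conditioning on the outermost one shows that $\phi(E_u)\ge\phi'(E_u)-Ce^{-cmL}$. Since $\langle\sigma_u\sigma_v\rangle^+_\beta\le\phi(E_u\cap E_v)$ and $\langle\sigma_u\rangle^+_\beta=\phi(u\leftrightarrow\infty)$, the claim follows.
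\end{proof}

\section{Applications to circle patterns}\label{sec:circle}

In this section we prove Corollary~\ref{cor:circle}, and show that its assumptions are needed.

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
The assumption implies $\Lip(\frac12,\delta_L)$ in $\D(0,10L)$, with $\delta_L=o(L/\log\log L)$. For $\beta\le1$, Theorem~\ref{thm:cross} applies to infinitely many disjoint annuli around the origin, so there is no infinite cluster.

Let $\beta>1$, and consider dual circuits around the origin whose maximal modulus lies in $[L,2L)$. As in the previous proof, the probability that one of them is dual-open is at most $C\exp(-c\log\beta\cdot L/\delta_L)$. This is summable over $L=2^k$. So with positive probability some fixed disc is connected to infinity, and by finite energy so is $v$.

The last assertion is shown by Example~\ref{ex:sharp}.
\end{proof}

\begin{example}\label{ex:sharp}
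We place the vertices of $\mathbb G^*$ on concentric circles, each carrying a regular $n$-gon with $n$ a large power of $2$. A circle of radius $\rho$ is followed by one of radius $\rho(1+2\pi/n)$. Usually the next polygon has its vertices at the same angles, and the faces in between are isosceles trapezoids close to squares. To double $n$, we replace each angle $\theta$ by $\theta\pm\pi/(2n)$ on the next circle. The faces in between are then isosceles trapezoids and acute triangles. All faces contain their circumcenters, and the couplings are bounded by some $J_0$.

Fix $M\ge1$, and keep $n=2^k$ for $\lceil e^{M2^k}\rceil$ circles. In this range $\log\log|v|$ is of order $M2^k$, and $r_v$ is of order $|v|/2^k$. Hence $r_v=O(|v|/\log\log|v|)$.

The $2^k$ edges of $\mathbb G$ crossing one polygon separate the origin from infinity. Given all other edges, they are all closed with probability at least $e^{-2\beta J_02^k}$. If $M>2\beta J_0$, then almost surely this happens for infinitely many polygons, and the magnetization vanishes. Thus $\beta_c\ge M/(2J_0)$ can be arbitrarily large.
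\end{example}

\begin{remark}
The tiling must also cover the plane. For a circle pattern in a bounded domain, $H$ is bounded. The proof of Theorem~\ref{thm:mag} then applies with $\Phi(t)=\min(t,T)-\inf H+1$, for which $J^\Phi\le J$. It shows that the magnetization is positive already at $\beta=1$, for both the model and its dual.
\end{remark}

\end{document}
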